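# Singular times of three-dimensional Ricci flow do not accumulate

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the Ricci flow through singularities, starting from any closed orientable Riemannian three-manifold, has finitely many singular times in every bounded time interval. Every neck singularity has finite order and is isolated, unless a whole component collapses at once. We also show that the curvature blow-up exponent of a closed three-dimensional Ricci flow is always $2-2/k$ for an integer $k\ge2$. No symmetry or genericity is assumed.

## 1. Introduction

All manifolds are orientable. Gu and Zhu [GZ] proved that the Ricci flow on a sphere can form a Type II singularity, a degenerate neckpinch. This raises the question of how degenerate a singularity can be. It has two standard forms.

**Which blow-up rates occur?** Angenent, Isenberg and Knopf [AIK] constructed rotationally symmetric solutions with curvature of order $(T-t)^{-2+2/k}$ for each integer $k\ge3$. They asked whether compact solutions can have other rates. Under rotational symmetry, Buttsworth, Hallgren and Zhang [BHZ] proved the upper bound $C(T-t)^{-2}$.

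**Can singularities accumulate?** Perelman's description of a singular time allows infinitely many horns [P2, §3]. The canonical flow through singularities was constructed by Kleiner and Lott [KL1] and proved unique by Bamler and Kleiner [BK]. Its set of singular times has dimension at most $1/2$ [KL2]. Building on the work of Fang and Li [FL], Li [Li] proved that this set has zero $\mathcal H^{1/2}$-measure, and conjectured that it is finite. For mean curvature flow of surfaces, finiteness is known for surfaces of rotation [AAG] and for generic initial data [DHS].

We address both questions for arbitrary initial metrics. Call $T$ a *singular time* if the scalar curvature $R$ tends to infinity along a sequence of spacetime points whose times tend to $T$.

**Theorem A.** *The singular Ricci flow starting from any closed Riemannian three-manifold has finitely many singular times in each bounded time interval.*

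Between consecutive singular times the flow is an ordinary Ricci flow on a closed manifold. A flow that becomes extinct has finitely many singular times altogether.

Where $R>0$, put $\nu=\lambda_{\min}(\mathrm{Ric})/R$. This vanishes on the round cylinder. In the next two theorems, $(M,g(t))_{0\le t<T}$ is a maximal Ricci flow on a closed connected three-manifold, with $T<\infty$. Let $\Omega$ be the open set of points at which the curvature stays bounded. Let $\Sigma$ be the set of *neck points*, at which $R\to\infty$ and $\nu\to0$ as $t\to T$.

**Theorem B.** *One of the following holds.*

1. *$M$ shrinks to a round point.*
2. *$M$ collapses as a single neck: $(T-t)R\to1$ and $\nu\to0$ uniformly on $M$.*
3. *There are $p_1,\dots,p_m\in\Sigma$ and $C<\infty$ such that $\Sigma\subset\bigcup_iB_{g(t)}(p_i,C\sqrt{T-t})$ for all $t$ near $T$. The set $\Omega$ has at most $2m$ components, and finitely many horns.*

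**Theorem C.** *Let $K(t)=\max_M|\mathrm{Rm}|(\cdot,t)$. There is an integer $k\ge2$ such that*
$$\limsup_{t\to T}\frac{\log K(t)}{|\log(T-t)|}=2-\frac2k .$$
*If $k\ge3$, then $0<\limsup_{t\to T}(T-t)^{2-2/k}K(t)<\infty$.*

Every $k$ occurs, by [AIK] and the round sphere. We do not prove that $k=2$ forces Type I, and we do not exclude a sequence of singular times tending to infinity.

**Idea of the proof.** On a neck, $t+1/R$ predicts when each cross-section collapses. We continue the metric holomorphically in the axial variable. If the predicted collapse time vanishes to finite order, its dominant Taylor coefficient gives a monotone integer, and the singularity is isolated (§4). Otherwise we spread the vanishing along the axis by the three circles theorem (§5). Each round of that argument loses a fixed factor in the width of the complex domain, but brings us exponentially closer to the singular time. So it can be repeated forever over a fixed real interval, and the whole interval collapses.

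Several classical ideas are used: DeTurck's gauge, the parameter trick for analyticity [An, EPS], the central index of Wiman–Valiron theory, and the Lyapunov–Perron method. Lemma 2.1 is a version of the neck stability theorem of [KL1].

## 2. Neck lines

Let $\mathcal M$ be a singular Ricci flow, with time function $\mathfrak t$ and time slices $(\mathcal M_t,g_t)$. The integral curves of its time vector field are called *worldlines*. We fix an arbitrarily large $T_*$ and work in $\mathcal M_{\le T_*}$. We use the following known facts.

**(F1)** $R$ is bounded below and proper on $\mathcal M_{\le T_*}$ [KL1]. In particular, a worldline continues as long as $R$ stays bounded on it.

**(F2)** If $R(x_i)\to\infty$, the parabolic rescalings by $R(x_i)$ based at $x_i$ subconverge smoothly, at nonpositive times, to a $\kappa$-solution. Each component of a time slice has finitely many ends, and each end is a horn. See [P1, §12], [P2, §3], [KL1, §5].

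**(F3)** A three-dimensional $\kappa$-solution is either *cylindrical* (a quotient of the shrinking round cylinder) or positively curved. In the second case it is the Bryant soliton [Br], or it is compact and becomes round [H]. Unless it is a shrinking spherical space form, its asymptotic soliton is cylindrical [P1, §11], [P2, §1].

So if $\nu$ vanishes at one point of a $\kappa$-solution, the solution is cylindrical, and then $\nu\equiv0$ and $\partial_tR^{-1}\equiv-1$.

A *neck line* is a worldline $\gamma$ along which $R\to\infty$ and $\nu\to0$ as $t$ increases to some $T$. We call $T$ its *death time*. A *pinch time* is the death time of some neck line.

**Lemma 2.1.** *For every small $\delta>0$ there is $Q$ with the following property. If $R(x)\ge2Q$ and $|\nu(x)|\le1/Q$, then the worldline through $x$ extends backward for time $1/(4Q)$, and along it $|\nu|<\delta$ and $|\partial_tR^{-1}+1|\le\frac12$.*

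*Proof.* By (F2), the derivative bound holds wherever $|\nu|\le\delta$ and $R\ge Q$. Take $Q>\max_{\mathcal M_0}R$. It then suffices to show that $|\nu|$ cannot reach $\delta$.

Otherwise there are worldlines $\gamma_i$ on $[t_i,t_i']$ along which $R\ge i$ and $|\nu|\le\delta$, with $|\nu|=\delta$ at $t_i$ and $|\nu|\le1/i$ at $t_i'$. Rescale so that $t_i=0$ and $R(\gamma_i(0))=1$. Then $t_i'\le2$.

If $R(\gamma_i(t_i'))$ has a bounded subsequence, the limit at $\gamma_i(t_i')$ is cylindrical. This contradicts $|\nu(\gamma_i(0))|=\delta$.

If not, let $t_i'\to t'>0$ and apply (F2) at $\gamma_i(t)$ for each $t<t'$. We get a $\kappa$-solution on $(-\infty,t')$ with a worldline on which $R\to\infty$ and $\nu\le\delta$ for $t\geq 0$, and $\nu=\delta$ at time $0$. It can be neither cylindrical, nor the Bryant soliton, nor compact. This contradicts (F3). ∎

**Lemma 2.2.** *There is $\tau_0\in(0,1)$ such that the following hold.*

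(a) *A neck line with death time $T$ is defined on $[T-\tau_0,T)$ and satisfies $\frac12\le(T-t)R\le2$ there. For each $A$, we have $\nu\to0$ and $(T-t)R\to1$ on $B(\gamma(t),A\sqrt{T-t})$ as $T-t\to0$, uniformly over all neck lines $\gamma$.*

(b) *If $R(x_i)\to\infty$, $\nu(x_i)\to0$ and $\mathfrak t(x_i)\to T$, then the worldlines through $x_i$ subconverge on $[T-\tau_0,T)$ to a neck line with death time $T$. In particular, every sequence of neck lines has a subsequence converging to a neck line, with convergence of the death times.*

(c) *If $R(x_i)\to\infty$, $\mathfrak t(x_i)\to T$, and the limit in (F2) is not a shrinking space form, then $T$ is a pinch time.*

*Proof.* Lemma 2.1 with one fixed $\delta$ gives $\tau_0$ and the bounds on $R$. By (F1) these bounds give convergent subsequences of worldlines. Lemma 2.1 with $\delta\to0$ gives a uniform rate for $\nu\to0$, which passes to limits. Then (F2) gives $\partial_tR^{-1}\to-1$ and the statement about balls. This proves (a) and (b). In (c), the limit contains points with arbitrarily small $\nu$ by (F3), so (b) applies to a diagonal sequence. ∎

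Call a neck line $\gamma$ *thick* if there are $r>0$ and times $t_n$ tending to its death time such that every worldline through $B(\gamma(t_n),r)$ is a neck line with the same death time. Sections 3–5 prove the following.

**Theorem 2.3.** *A neck line $\gamma$ with death time $T\le T_*-1$ has one of the following properties.*

(I) *There are $t_1<T$, a neighborhood $V$ of $\gamma(t_1)$, and $C<\infty$ as follows. Every neck line $\gamma'$ through $V$ with death time at most $T+\tau_0/2$ has death time $T$, and satisfies $d_t(\gamma(t),\gamma'(t))\le C\sqrt{T-t}$ on $[t_1,T)$.*

(II) *There are $t_1<T$ and a neighborhood $V$ of $\gamma(t_1)$ such that every worldline through $V$ is a thick neck line with death time $T$.*

## 3. Holomorphic charts

We write $D(z,r)$ for an open disc in $\mathbb C$, and $D(r)=D(0,r)$. Positive constants $c,C$ are universal unless stated otherwise.

### 3.1. The equation

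Let $(S,g_S)$ be the unit two-sphere. Put $\bar g_\tau=dy^2+2|\tau|g_S$ for $\tau\in[-1,-\frac14]$, and $\bar g=\bar g_{-1}$. Write a symmetric two-tensor at time $\tau$ as
$$u=2|\tau|(\varphi g_S+\xi)+|\tau|^{1/2}\sigma\,dy+\beta\,dy^2,$$
where $\varphi,\beta$ are functions, $\sigma$ is a one-form, and $\xi$ is a trace-free tensor on $S$. We regard $u$ as a function of $y$ with values in the complex Banach space $B$ of $C^{10}$ quadruples $(\varphi,\xi,\sigma,\beta)$.

For $v\in B$, let $a(v)$ and $b(v)$ be the means of $\varphi$ and $\beta$ over $S$. With $\mathbf a=(1,0,0,0)$ and $\mathbf b=(0,0,0,1)$, write
$$v=a(v)\mathbf a+b(v)\mathbf b+v^s,\qquad v^\perp=a(v)\mathbf a+v^s .$$

For $\tilde g=\bar g_\tau+u$ we use the equation
$$\partial_\tau\tilde g=-2\mathrm{Ric}(\tilde g)+\mathcal L_{W+Z}\,\tilde g,\qquad W^l=\tilde g^{ij}(\tilde\Gamma^l_{ij}-\bar\Gamma^l_{ij}),\qquad Z=\frac{1}{8\tau^2}\nabla^S\,\Pi(\mathrm{tr}_S\tilde g).\tag{3.1}$$
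Here $\Pi$ is the projection onto first spherical harmonics on each sphere $\{y\}\times S$. The field $W$ is DeTurck's. The field $Z$ damps the conformal motions of $S$ and contributes only terms of order at most one.

Equation (3.1) is holomorphic in $u$, and is invariant under translations and dilations of $y$. Its linearization at $u=0$ is a heat operator plus lower-order terms.

Let $X=C^{5/2}(\mathbb R\times S)$. Let $Y=C^{5/2,5/4}$ and $Y'=C^{1/2,1/4}$ be the parabolic Hölder spaces on $\mathbb R\times S\times[-1,-\frac14]$. Schauder theory and the holomorphic implicit function theorem give the following.

**(S)** Add a forcing term $E$ to (3.1). In the equations for the components of $u$, replace $\partial_y$ by $(1+\omega(y))^{-1}\partial_y$. If the complex data $u_0\in X$, $E\in Y'$ and $\omega\in C^2(\mathbb R)$ are small, there is a unique small solution $u\in Y$ with initial value $u_0$. It depends holomorphically on the data, and $\|u\|_Y\le C(\|u_0\|_X+\|E\|_{Y'})$.

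For $E=\omega=0$, put $\mathbf F(u_0)=u(0,-\frac14)$. By interior estimates, $\mathbf F$ is a bounded holomorphic map from a ball in $X$ to $B$.

**Lemma 3.1.** *There is $\epsilon_1>0$ as follows. Let $u,u'$ be complex solutions of (3.1) over $|y|\le A$, with $A\ge3$. If they have the same initial value and $Y$-norms at most $\epsilon_1$, then $|(u-u')(0,-\frac14)|_B\le Ce^{-A}$.*

*Proof.* The difference solves a small linear perturbation of the linearized equation. Multiply it by $1/\cosh 3y$ and by a cutoff equal to $1$ for $|y|\le A-1$. The product has zero initial value and solves a uniformly parabolic linear system with right-hand side $O(e^{-3A})$ in $Y'$. Hence $u-u'=O(e^{-3A})$ in $C^0$ for $|y|\le1$. Now interpolate with the interior $C^{20}$ bounds. ∎

Let $f$ be the restriction of $\mathbf F$ to data independent of $y$, and let $L=Df(0)$.

**Lemma 3.2.** *There is an equivalent norm $|v|=\max(|a(v)|,|b(v)|,|v^s|)$ on $B$ such that $L$ preserves the splitting above and*
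$$L\mathbf a=4\mathbf a,\qquad L\mathbf b=\mathbf b,\qquad|Lv^s|\le\tfrac23|v^s|.$$
*Moreover, for small $v$,*
$$|f(v)-Lv|\le C|v||v^\perp|,\qquad|a(f(v))-4a(v)|\le C|v^\perp|^2.\tag{3.2}$$

*Proof.* With $\Delta$ the rough Laplacian of $S$, the linearized equations are
$$2|\tau|\varphi_\tau=\Delta\varphi+2\varphi-2\Pi\varphi,\quad 2|\tau|\xi_\tau=\Delta\xi-2\xi,\quad2|\tau|\sigma_\tau=\Delta\sigma,\quad2|\tau|\beta_\tau=\Delta\beta .$$
The right-hand side has eigenvalue $2$ on $\mathbf a$, eigenvalue $0$ on $\mathbf b$, and eigenvalues at most $-1$ on the complement. An eigenvalue $\lambda$ gives the eigenvalue $2^\lambda$ of the compact operator $L$. So $L$ has spectral radius at most $\frac12$ on the complement, and the norm exists.

We have $f(b\mathbf b)=b\mathbf b$, which gives the first estimate. For small real $b$, a dilation of $y$ takes $0$ to $b\mathbf b$, commutes with $f$, and preserves $a$. Hence $a\circ Df(b\mathbf b)=4a$. This extends to complex $b$ by holomorphy and gives the second estimate. ∎

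### 3.2. Charts and their successors

Fix a *reference time* $T$. A *chart* at time $t<T$ is a local diffeomorphism $\Phi:I\times S\to\mathcal M_t$, where $I$ is a bounded open interval. It need not be injective, so quotient necks need no separate treatment. Its *defect* is
$$h=(T-t)^{-1}\Phi^*g_t-\bar g .$$
The chart is *centered* at a worldline $\gamma$ if $\gamma(t)\in\Phi(\{0\}\times S)$. We say that $h$ is *holomorphic on* $U\subset\mathbb C$ if $U\cap\mathbb R\subset I$ and $h$ has a $B$-valued holomorphic extension to $U$.

For a small universal $c_0>0$, define the rhombus
$$\Diamond(x,r)=\{z:|\mathrm{Re}\,z-x|+c_0^{-1}|\mathrm{Im}\,z|<r\},\qquad x\in\mathbb R .$$
It contains $D(x,c_0r/2)$. It also contains $D(z,d)$ whenever $z\in\Diamond(x,r-2d/c_0)$. Fix a smooth cutoff $\chi$, equal to $1$ on $[-1,1]$ and supported in $[-2,2]$.

**Lemma 3.3.** *There are $c_0,\epsilon_0,A_0>0$ such that, after decreasing $\tau_0$, the following holds. Let $\Phi$ be a chart with $T-t\le\tau_0$ and $\|h\|_{C^{10}(I\times S)}\le\epsilon_0$. Let $I'$ be $I$ with length $4$ removed at each end. Then there is a chart $\Phi'$ on $2I'\times S$ at time $t'=T-(T-t)/4$, called a successor of $\Phi$, with the following properties. Write $h'$ for its defect, and $h^+(y)=h'(2y)$.*

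(a) *If $\mathrm{dist}(y,\partial I)\ge6$, the worldline through $\Phi(y,\vartheta)$ reaches a point $\Phi'(2y',\vartheta')$ with $|y'-y|\le1$. The rescaled flow, pulled back along these worldlines, is $\frac1{100}$-close to $\bar g_\tau$ in $C^2$.*

(b) *If $h$ is holomorphic with $|h|\le\epsilon_0$ on $\Diamond(x,r)$, then $h^+$ is holomorphic on $\Diamond(x,r-A_0)$. Whenever $A\ge3$ and $D(z,3A)\subset\Diamond(x,r-A_0)$,*
$$\big|h^+(z)-\mathbf F\big(\chi(\cdot/A)\,h(z+\cdot)\big)\big|\le Ce^{-A}.$$

*Proof. Step 1: the flow survives.* Let $g^*_\tau$ be $(T-t)^{-1}g_{T+\tau(T-t)}$, pulled back along worldlines and by $\Phi$. Let $\eta>0$. We claim that for small $\epsilon_0$ and $\tau_0$, the flow $g^*$ is defined and $\eta$-close to $\bar g_\tau$ in $C^9$ at distance at least $1$ from $\partial I$.

Take a sequence of such points with $\epsilon_0,\tau_0\to0$. At these points $(T-t)R\to1$ and $\nu\to0$. Follow each worldline until time $t'$, or until $(T-t)R$ leaves $[\frac12,8]$. The limit (F2) at the endpoint has a zero of $\nu$. So it is cylindrical, with $R=1/|\tau|$, and the endpoint is at time $t'$.

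Near the chosen points, the maps $\Phi$ subconverge in $C^{10}$ to a local isometry of cylinders at time $-1$. Such a map is a local isometry at every time. This proves the claim.

*Step 2: the gauge.* Let $\zeta$ be a cutoff on $I$ which vanishes within distance $1$ of $\partial I$ and equals $1$ beyond distance $2$. Put $\hat g=\bar g_\tau+\zeta(g^*-\bar g_\tau)$. On $\mathbb R\times S$, solve the modified harmonic map flow
$$\partial_\tau\Psi=\Delta_{\hat g,\bar g}\Psi-Z(\Psi_*\hat g)\circ\Psi,\qquad\Psi_{-1}=\mathrm{id}.$$
Writing $\Psi=\exp w$, this is a linear parabolic system for $w$ plus a remainder. The remainder is $O(\eta)$ at $w=0$. On small balls it has small Lipschitz constant from $C^{9/2,9/4}$ to $C^{5/2,5/4}$; the $Z$ term uses one derivative for $d\Psi$ and one for composition. So the contraction principle gives diffeomorphisms $\Psi_\tau$ that are $C\eta$-close to the identity.

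Then $u=\Psi_*\hat g-\bar g_\tau$ solves (3.1) with initial value $\zeta h$ and with a forcing term $E$ supported within distance $3$ of $\partial I$. Also $\|u\|_Y+\|E\|_{Y'}\le C\eta$. Define $\Phi'(2y,\vartheta)$ to be the point at time $t'$ on the worldline through $\Phi(\Psi_{-1/4}^{-1}(y,\vartheta))$. Then $h^+=u(\cdot,-\frac14)$, and (a) holds.

*Step 3: moving the real axis.* Let $A_0=1+20/c_0$. Let $\psi$ be a mollification, at scale $1$, of
$$c_0\big(r-A_0+1-|y-x|\big)_+.$$
Then $\|\psi'\|_{C^m}\le C_mc_0$ for all $m$. For $|\mathrm{Re}\,\lambda|<1/r$, $|\mathrm{Im}\,\lambda|<1$ and $y\in\operatorname{supp}\psi$, the unit disc about $y+\lambda\psi(y)$ lies in $\Diamond(x,r)$.

If $c_0$, $\eta$ and $\epsilon_0$ are small, (S) gives a solution $u^\lambda$ with data
$$u_0(y)=(\zeta h)(y+\lambda\psi(y)),\qquad E,\qquad\omega=\lambda\psi'.$$
It is holomorphic in $\lambda$. The supports of $E$ and $\psi$ are disjoint. So for real $\lambda$, uniqueness gives $u^\lambda(y,\tau)=u(y+\lambda\psi(y),\tau)$.

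For each $y$ with $\psi(y)>0$, the map $z\mapsto u^{(z-y)/\psi(y)}(y,\cdot)$ therefore extends $u$ holomorphically to a rectangle centered at $y$, of half-height $\psi(y)$. Two such rectangles meet in a connected set that contains real points, or not at all. Thus the extensions agree, and together they cover $\Diamond(x,r-A_0)$.

The extension solves (3.1) by analytic continuation. At $\tau=-\frac14$ it is $B$-valued and holomorphic, by interior estimates for $u^\lambda$. By Cauchy's estimates, $u(z+\cdot,\cdot)$ has $Y$-norm at most $C(\eta+\epsilon_0)\le\epsilon_1$ over $[-A,A]$. Lemma 3.1 now gives (b). ∎

**Lemma 3.4.** *Let $\gamma$ be a neck line with death time $T$, and let $\ell\ge1$. At times arbitrarily close to $T$, there are charts centered at $\gamma$ whose defect is holomorphic with $|h|\le1/\ell$ on $D(\ell)$.*

*Proof.* By Lemma 2.2 and (F2), there are centered charts on arbitrarily long intervals about $0$ with arbitrarily small defect. For these, $\eta$ in the preceding proof is arbitrarily small. Fix a compactly supported $\psi$ with $\psi(0)=4\ell$ and $\|\psi'\|_{C^2}$ small.

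For real $|\lambda|<1$, the function $u(y+\lambda(\tau+1)\psi(y),\tau)$ has initial value $\zeta h$. It solves the equation in (S) with $\omega=\lambda(\tau+1)\psi'$ and the extra term $\lambda\psi(1+\omega)^{-1}\partial_y$. This term is linear and of lower order, so (S) still applies, with constants depending on $\ell$.

Letting $\lambda$ range over the unit disc and evaluating at $y=0$, we extend $h^+$ to $D(3\ell)$ with arbitrarily small norm. Finally, recenter the successor at $\gamma$. ∎

### 3.3. Chains

Start with a chart $\Phi_0$ centered at a worldline $\gamma$. Given $\Phi_n$, restrict it to the largest interval around the position of $\gamma$ on which the pointwise $C^{10}$ norm of the defect is less than $\epsilon_0$. Let $\Phi_{n+1}$ be a successor of this restriction. Continue as long as Lemma 3.3(a) applies to $\gamma$. We call the result a *chain*. A tail of a chain, recentered by a translation, is again a chain.

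In $\Phi_n$ we use the coordinate $x=2^{-n}y$, and we write the defect as $H_n(x)$. During step $n$, the $x$-coordinate of a worldline changes by at most $2^{-n}$. In particular, $\gamma$ always has $|x|\le2$.

Fix $\mu=\frac1{10}$ and a small universal $\epsilon\ll\epsilon_0$. In expressions $C\epsilon$, the constant $C$ does not depend on $\epsilon$. The parameter $\ell$ is always assumed to be large. Put
$$\ell_n=2^n\ell,\qquad A_n=\ell_n^{1/4},\qquad d_n=2^{-n}\ell_n^{1/2}.$$
Then $d_n\le\sqrt\ell$ and $\sum d_n\le4\sqrt\ell$. For a small holomorphic $G:D(x,d_n)\to B$, define
$$\mathcal N_n(G)(x)=\mathbf F\big(\chi(\cdot/A_n)\,G(x+2^{-n}\cdot)\big)-LG(x).$$
This is holomorphic in $x$.

By Cauchy's estimates, replacing $G(x+2^{-n}\cdot)$ by $G(x)$ changes the argument of $\mathbf F$ by $O(A_n/\ell_n^{1/2})$ in $X$. By Lemma 3.1, removing the cutoff then costs $O(e^{-A_n})$. Hence
$$\mathcal N_n(G)(x)=(f-L)(G(x))+O(\ell_n^{-1/4}).$$
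The error is holomorphic in $G$ on a ball of universal radius. So it also has Lipschitz constant $O(\ell_n^{-1/4})$ on a smaller ball. If $|G|,|G'|\le10\epsilon$ on $D(x,d_n)$, we obtain from (3.2)
$$|\mathcal N_n(G)(x)|\le C\epsilon|G^\perp(x)|+C\ell_n^{-1/4},\qquad|a(\mathcal N_n(G)(x))|\le C|G^\perp(x)|^2+C\ell_n^{-1/4},\tag{3.3}$$
$$|\mathcal N_n(G)(x)-\mathcal N_n(G')(x)|\le C\epsilon\sup_{D(x,d_n)}|G-G'|.\tag{3.4}$$

For a compact interval $J\ni0$, put $\Diamond(J,r)=\bigcup_{x\in J}\Diamond(x,r)$. Let $C_0=4/c_0$.

**Lemma 3.5.** *Suppose $r\ge\ell^{2/3}$, and $H_n$ is holomorphic with $|H_n|\le10\epsilon$ on $\Diamond(J,r)$. Then the chain continues, $H_{n+1}$ is holomorphic on $\Diamond(J,r-C_0d_n)$, and there*
$$H_{n+1}=LH_n+\mathcal N_n(H_n)+O(e^{-A_n}).\tag{3.5}$$

*Proof.* By Cauchy's estimates, the defect has $C^{10}$ norm at most $C\epsilon<\epsilon_0$ on the real part of $\Diamond(J,r-C_0d_n/2)$. This real interval contains the position of $\gamma$. Apply Lemma 3.3(b) to each rhombus, with $A=A_n$. ∎

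Call a centered chart *$\ell$-good* if its defect is holomorphic on $D(\ell)$, with $|h^\perp|\le\ell^{-\mu}$ and $|b(h)|\le\epsilon$. Such a chart is also good for smaller values of $\ell$.

**Lemma 3.6.** *Let a chain start from an $\ell$-good chart, and put $m=\sup_{D(\ell)}|a(H_0)|+\ell^{-3\mu/2}$. Let $N\ge0$ be the largest integer with $4^Nm\le2\ell_N^{-\mu}$, so that $4^Nm\asymp\ell_N^{-\mu}$. Then for $n\le N$ the function $H_n$ exists and is holomorphic on $D(c_0\ell/4)$, where*
$$|H_n^\perp|\le2\ell_n^{-\mu},\qquad|b(H_n)-b(H_0)|\le\ell^{-\mu},\qquad|4^{-n}a(H_n)-a(H_0)|\le C\ell^{-2\mu}.$$

*Proof.* Argue by induction on the rhombi $\Diamond(0,\ell-C_0\sum_{i<n}d_i)$, which contain $D(c_0\ell/4)$. By (3.3) and (3.5), the error $e_n=H_{n+1}-LH_n$ satisfies $|e_n|\le C\epsilon\ell_n^{-\mu}$ and $|a(e_n)|\le C\ell_n^{-2\mu}$. Summing gives the last two estimates.

These imply $|a(H_{n+1})|\le4^{n+1}m\le2\ell_{n+1}^{-\mu}$ for $n<N$. Finally,
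$$|H^s_{n+1}|\le(\tfrac43+C\epsilon)\ell_n^{-\mu}\le2\ell_{n+1}^{-\mu}.\qquad∎$$

## 4. Finite order

Fix $q\le c_0/100$ with $q^{-\mu}\ge100$. The *profile* of an $\ell$-good chart is
$$p(z)=\ell^\mu a(h(\ell z))=\sum_{i\ge0}\alpha_iz^i .$$
It is bounded by $1$ on the unit disc. Put $\mathfrak m=\max_i|\alpha_i|$. The *index* of the chart is the least $k$ with $|\alpha_k|=\mathfrak m$.

For real $|z|\le\frac12$, the mean of $(T-t)R$ over the sphere $y=\ell z$ is
$$1-\ell^{-\mu}p(z)+O(\ell^{-2\mu}).\tag{4.1}$$
Indeed, the $y$-derivatives of $h$ are $O(1/\ell)$ there. The scalar curvature of $\bar g+b\,dy^2$ is $1$, and its variation in a $y$-independent direction $v$ has mean $-a(v)$.

### 4.1. Zooming

Given an $\ell$-good chart, apply Lemma 3.6 with $\ell/2$ in place of $\ell$. Let $x_*$ be the position of the central worldline in $\Phi_N$. Put $\lambda=(1+b(H_N(x_*)))^{1/2}$, and give $\Phi_N$ the new coordinate and radius
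$$y'=\lambda2^N(x-x_*),\qquad\ell'=q\lambda2^N\ell .$$
We call this chart the *zoom*, and mark its data with primes.

The zoom has $b(h'(0))=0$. On $D(\ell')$ it satisfies $|h'^\perp|\le\frac12\ell'^{-\mu}$, by the choice of $q$. It also satisfies $|b(h')|\le\epsilon/2$, because by Schwarz's lemma $b(H_0)$ oscillates by at most $8q\epsilon$ on $D(2q\ell)$. So the zoom is $\ell'$-good.

Since $|x_*|\le2$, Lemma 3.6 gives $p'(z)=\Lambda\,(p(qz)+O(\ell^{-\mu}))$ on the unit disc, with $\Lambda=4^N(\ell'/\ell)^\mu$. Therefore, uniformly in $i$,
$$\alpha_i'=\Lambda\big(q^i\alpha_i+O(\ell^{-\mu})\big),\qquad\Lambda\asymp\Big(\frac{\ell'}{\ell}\Big)^{2+\mu}\asymp\Big(\sup_{D(1/2)}|p|+\ell^{-\mu/2}\Big)^{-1}.\tag{4.2}$$

Consider an $\ell$-good chart centered at a neck line, whose reference time $T$ is the death time of that line. Call it *active* if
$$\ell\ge\ell_*,\qquad T-t\le\tau_*,\qquad q^k\ge\ell^{-\mu/5},\qquad q^k\mathfrak m\ge\ell^{-\mu/2}.$$

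**Lemma 4.1.** *Choose $\ell_*$ large, and then $\tau_*\le\tau_0$ small. The zoom of an active chart is then active, with $k'\le k$ and $\mathfrak m'\ge cq^k$. Under repeated zooms, the time tends to $T$ and the radius tends to infinity.*

*Proof.* The error $O(\ell^{-\mu})$ in (4.2) is at most $q^k\mathfrak m/10$. Hence $|\alpha_k'|\ge\frac9{10}\Lambda q^k\mathfrak m$, while $|\alpha_i'|\le(q+\frac1{10})\Lambda q^k\mathfrak m$ for $i>k$. Also $\Lambda\ge c/\mathfrak m$. So $k'\le k$ and $\mathfrak m'\ge cq^k$.

Suppose $\ell'\ge2\ell$. Then $q^{k'}\mathfrak m'\ge c\ell^{-2\mu/5}\ge\ell'^{-\mu/2}$, and the zoom is active.

Suppose $\ell'<2\ell$. Then (4.2) gives $\Lambda\asymp1$ and $\sup_{D(1/2)}|p|\ge c$. So $|\alpha_i|\ge c$ for some $i\le C$, and therefore $\mathfrak m'\ge c$ and $k'\le C$. By Montel's theorem we also have $\sup_{[-1/2,1/2]}|p|\ge c$.

By (4.1), it follows that $|(T-t)R-1|\ge c\ell^{-\mu}$ somewhere within distance $\ell\sqrt{T-t}$ of the neck line. Lemma 2.2(a) then forces $\ell\ge\mathcal E(T-t)$, where $\mathcal E(\tau)\to\infty$ as $\tau\to0$ and $\mathcal E$ does not depend on the neck line. Since $\ell'\ge q\ell/2$, the zoom is active if $\tau_*$ is small.

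Thus we can zoom forever. A zoom with $N=0$ at least halves the radius, and the radius stays above $\ell_*$. So $N\ge1$ infinitely often, and $t\to T$. Finally, $\ell'\ge\min(2\ell,\frac q2\mathcal E(T-t))$ shows that the radius tends to infinity. ∎

Suppose $\gamma$ has an active chart. In the rest of this section and in §7, the subscript $j$ refers to its $j$-th zoom. Thus we have charts $\Phi_j$, times $t_j$, radii $\ell_j$ and profiles $p_j$. Constants may now depend on this sequence. The index is eventually a constant $k$, which we call the *order*. Put
$$\Theta_j=(T-t_j)\,\ell_j^{-\mu}\alpha_{k,j},\qquad r_j=\ell_j\sqrt{T-t_j}.$$

**Lemma 4.2.** *We have $\mathfrak m_j\asymp1$ and $p_j/\alpha_{k,j}\to z^k$ locally uniformly on the unit disc. The zooms take a bounded number of steps, and*
$$\Theta_{j+1}=q^k\Theta_j\big(1+O(\ell_j^{-\mu})\big),\qquad r_{j+1}=q\,r_j\big(1+O(\ell_j^{-\mu})\big).\tag{4.3}$$
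*Moreover $k\ge2$. Consequently every active chart has index at least $2$.*

*Proof.* Lemma 4.1 gives $\mathfrak m_j\asymp1$. Hence $\Lambda_j\asymp1$, and the number of steps is bounded. The ratios $\varrho_{i,j}=\alpha_{i,j}/\alpha_{k,j}$ are eventually bounded by $1$, and satisfy
$$\varrho_{i,j+1}=q^{i-k}\varrho_{i,j}+o(1).$$
Taking the upper limit of absolute values shows that $\varrho_{i,j}\to0$ for $i\ne k$. This gives the convergence of the profiles.

The first formula in (4.3) follows from (4.2). For the second, note that $r_{j+1}=q\lambda_jr_j$. Here $\lambda_j=1+O(\ell_j^{-\mu})$, because $b$ vanishes at the center of a zoom.

Finally, $|\Theta_j|/r_j^2=\mathfrak m_j\ell_j^{-2-\mu}$ tends to zero, and the ratio of its consecutive terms tends to $q^{k-2}$. So $k\ge2$. The last assertion holds because the index never increases. ∎

### 4.2. Isolation

We need to move the center of a chart to $y_0$ and change its reference time to $T'$. Write $T'-t=(1+e)(T-t)$, with $e$ small. Use the coordinate $\tilde y$ defined by $y=y_0+\sqrt{1+e}\,\tilde y$. At corresponding points, the new defect satisfies
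$$a(\tilde h)=\frac{a(h)-e}{1+e},\qquad b(\tilde h)=b(h),\qquad|\tilde h^s|\le(1+C|e|)|h^s|.\tag{4.4}$$

**Proposition 4.3.** *A neck line that has an active chart satisfies* (I).

*Proof.* In $\Phi_j$ use the coordinate $z=y/\ell_j$. We claim that for large $j$, no neck line with death time $T'\le T+\tau_0/2$ passes through the part of $\Phi_j$ where $q/4\le|z|\le\frac12$.

Suppose that, along a subsequence, such lines pass through positions $z_j\to z_\infty\ne0$. At these points $(T-t_j)R\to1$. By Lemma 2.2(a), first $T_j'-t_j\to0$, and then
$$e_j=\frac{T_j'-t_j}{T-t_j}-1\to0.$$
Recenter at these lines using (4.4). After passing to a subsequence, there are two cases.

*Case 1: $|e_j|\ell_j^\mu\to\infty$.* Take the radius $\tilde\ell=(2|e_j|)^{-1/\mu}$. Then $\tilde\ell\to\infty$ and $\tilde\ell/\ell_j\to0$. The new chart is $\tilde\ell$-good, and its profile tends uniformly to $\pm\frac12$. So it is active with index $0$.

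*Case 2: $e_j\ell_j^\mu\to e_\infty$ and $\alpha_{k,j}\to\alpha\ne0$.* Take $\tilde\ell=s\ell_j$, with $s>0$ small and fixed. The new chart is $\tilde\ell$-good, and its profile tends uniformly to
$$w\mapsto s^\mu\big(\alpha(z_\infty+sw)^k-e_\infty\big).$$
For small $s$, the linear coefficient is larger in absolute value than all higher ones. So for large $j$ the chart is active with index at most $1$.

Both cases contradict Lemma 4.2. This proves the claim, say for $j\ge j_1$.

Let $V$ be the part of $\Phi_{j_1}$ where $|z|<q/4$. A worldline at position $|z_j|<q/4$ survives the zoom, and its new position satisfies
$$|qz_{j+1}-z_j|\le4/\ell_j.\tag{4.5}$$
In particular $|z_{j+1}|\le\frac12$. By the claim, a neck line through $V$ with death time at most $T+\tau_0/2$ has $|z_j|<q/4$ for all $j\ge j_1$. So its death time is $T$.

Since $k\ge2$, formula (4.3) and $|\Theta_j|/r_j^2\asymp\ell_j^{-2-\mu}$ give $\ell_{j+i}\ge c2^{-i}\ell_j$. Iterating (4.5),
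$$\ell_j|z_j|\le4\sum_{i\ge0}q^i\,\frac{\ell_j}{\ell_{j+i}}\le C.$$
This is the distance bound at the times $t_j$. Each zoom takes a bounded number of steps, so Lemma 3.3(a) gives the bound at the intermediate times. ∎

## 5. Infinite order

Suppose now that the neck line $\gamma$ has no active chart. We prove (II). All charts in this section are centered at $\gamma$ and have $T-t\le\tau_*$. We return to the notation $\ell_n=2^n\ell$.

There is a universal $\delta\in(0,\mu/2]$ such that every $\ell$-good chart with $\ell$ large satisfies
$$\sup_{D(\ell/4)}|a(h)|\le\ell^{-\mu-\delta}.\tag{5.1}$$
To see this, suppose (5.1) fails and regard the chart as $(\ell/2)$-good. Its profile then has $|\alpha_i|\le2^{-i}$ and $\mathfrak m\ge\ell^{-\delta}/4$. So $q^k\ge(\ell^{-\delta}/4)^{\log_2(1/q)}$. For small $\delta$ and large $\ell$, the chart would be active.

**Lemma 5.1.** *There is a universal $\rho\in(0,\frac1{10}]$ as follows. Let a chain start from an $\ell$-good chart with $|b(H_0)|\le\epsilon/2$, where $\ell$ is large. Then for all $n\le\ell^\rho$, the function $H_n$ exists and is holomorphic with $|H_n|\le2\epsilon$ on $D(\ell^{3/4})$.*

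*Proof.* Apply Lemma 3.6 with $\ell/4$ in place of $\ell$. By (5.1), $m\le C\ell^{-\mu-\delta}$, so $2^N\ge\ell^{\delta/3}$. After a translation, $\Phi_N$ is good with radius $q2^N\ell\ge\ell^{1+\delta/4}$. The function $b$ has changed by at most $2\ell^{-\mu}$.

Repeat this along the same chain. The changes of $b$ sum to less than $\epsilon/2$. After $i$ rounds, the radius in the coordinate $x$ is $q^i\ell$, and the number of steps is at least
$$\big((1+\delta/4)^i-1\big)\log_2\ell.$$
Take $i=\lfloor\log\ell/(5\log(1/q))\rfloor$. Then the radius is at least $\ell^{4/5}$, and the number of steps is at least a fixed positive power of $\ell$. All centers lie in $|x|\le2$. ∎

The next lemma is the main step. It extends survival near the center to survival along a long interval, without shortening that interval.

**Lemma 5.2.** *Let $\ell$ be large, and let $J\ni0$ be a compact interval with $|J|\le\ell\sqrt{\log\ell}$. Put $U(r)=\{z:\mathrm{dist}(z,J)<r\}$. Suppose a chain has $H_0$ holomorphic on $U(\ell)$, with $|H_0^\perp|\le\ell^{-\mu}$ and $|b(H_0)|\le\epsilon/2$. Then for $n\le\ell^{\rho/2}$ the function $H_n$ exists and is holomorphic on $U(q\ell)$, where*
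$$|H_n^\perp|\le3\ell_n^{-\mu},\qquad|b(H_n)-b(H_0)|\le2\ell^{-\mu}.$$

*Proof.* Let $K=\lfloor\ell^\rho\rfloor$, and put $Pv=v-a(v)\mathbf a$.

*Step 1: a comparison sequence that survives everywhere.* For a sequence $G=(G_0,\dots,G_K)$ of holomorphic functions, define
$$(\mathcal TG)_n=L^nPH_0+\sum_{i<n}L^{n-1-i}P\mathcal N_i(G_i)-\sum_{i=n}^{K-1}4^{n-1-i}\,a(\mathcal N_i(G_i))\,\mathbf a .$$
Then $(\mathcal TG)_{n+1}=L(\mathcal TG)_n+\mathcal N_n(G_n)$ and $P(\mathcal TG)_0=PH_0$.

Suppose that on $U(r)$, with $r\le\ell$, we have
$$|G_n^\perp|\le2\ell_n^{-\mu},\qquad|b(G_n)-b(H_0)|\le\ell^{-\mu}.\tag{5.2}$$
Then $|\mathcal N_i(G_i)|\le C\epsilon\ell_i^{-\mu}$ by (3.3). Summing geometric series shows that $\mathcal TG$ satisfies (5.2) on $U(r-\sqrt\ell)$.

Put $\|G\|_V=\max_n2^{-n}\sup_V|G_n|$. Suppose $V\subset U(\ell)$ contains the $\sqrt\ell$-neighborhood of $V'$. For sequences bounded by $10\epsilon$ on $V$, (3.4) gives
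$$\|\mathcal TG-\mathcal TG'\|_{V'}\le C\epsilon\|G-G'\|_V\le\tfrac14\|G-G'\|_V.\tag{5.3}$$

Let $G$ be the result of applying $\mathcal T$ exactly $K$ times to the sequence $(L^nPH_0)_n$. Since $(K+1)\sqrt\ell\le\ell/2$, the sequence $G$ satisfies (5.2) on $U(\ell/2)$, and $\|G-\mathcal TG\|_{U(\ell/2)}\le4^{-K}$. Hence on $U(\ell/2)$,
$$G_{n+1}=LG_n+\mathcal N_n(G_n)+O(2^{-K}),\qquad H_0-G_0=\theta\,\mathbf a,\tag{5.4}$$
where $\theta$ is a scalar holomorphic function with $|\theta|\le1$.

*Step 2: $\theta$ is very small near $0$.* By Lemmas 5.1 and 3.5, the sequence $H=(H_0,\dots,H_K)$ is bounded by $2\epsilon$ and satisfies (3.5) on $D(2\ell^{2/3})$. Sum the $P$-component of (3.5) forward from $0$, and the $a$-component backward from $K$. This gives
$$H_n-(\mathcal TH)_n=4^{n-K}a(H_K)\,\mathbf a+O(Ke^{-\ell^{1/4}}).$$
So $\|H-\mathcal TH\|\le C2^{-K}$ there. By (5.3), for $\ell^{2/3}\le r\le2\ell^{2/3}$,
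$$\|H-G\|_{D(r-\sqrt\ell)}\le\tfrac14\|H-G\|_{D(r)}+C2^{-K}.$$
We may iterate this $K$ times, since $K\sqrt\ell\le\ell^{2/3}$. It follows that $|\theta|\le C2^{-K}$ on $D(\ell^{2/3})$.

*Step 3: $\theta$ is very small along $J$.* The three circles theorem with radii $\ell^{2/3},\ell/8,\ell/2$ gives $-\log|\theta|\ge cK/\log\ell$ on $D(\ell/8)$.

Now move the center along $J$ in steps of length at most $\ell/16$, using the radii $\ell/16,\ell/8,\ell/2$. Each step multiplies the lower bound by $\frac23$. Thus on $U(\ell/8)$,
$$-\log|\theta|\ge\frac{cK}{\log\ell}\Big(\frac23\Big)^{16\sqrt{\log\ell}+1}\ge\ell^{2\rho/3}.$$

*Step 4: the flow follows the comparison sequence.* Let $\Delta_n$ be the supremum of $|H_n-G_n|$ on $\Diamond(J,\ell/8-C_0\sum_{i<n}d_i)$. These domains contain $U(q\ell)$. As long as $\Delta_n\le\epsilon$, Lemma 3.5 continues the chain on the next domain. By (3.4), (3.5) and (5.4),
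$$\Delta_{n+1}\le5\Delta_n+C2^{-K}.$$
By induction, $\Delta_n\le C5^n\exp(-\ell^{2\rho/3})\le\ell_n^{-\mu}$ for $n\le\ell^{\rho/2}$. Together with (5.2), this proves the lemma. ∎

**Proof of Theorem 2.3.** By Proposition 4.3, we may assume that $\gamma$ has no active chart. By Lemma 3.4, there is a chart at some time $t_0$ that satisfies the hypotheses of Lemma 5.2 with $J=[-10,10]$, a very large $\ell$, and $|b|\le\epsilon/4$. Fix a chain starting from it.

After $N=\lfloor\ell^{\rho/2}\rfloor$ steps, recenter by a translation. In the new coordinate, the interval $J$ has length $2^N|J|$. We take the new radius to be $\ell'=q2^N\ell$. The hypotheses of Lemma 5.2 hold again, for three reasons.

- We have $3\ell_N^{-\mu}\le\ell'^{-\mu}$.
- The ratio of length to radius has grown by the factor $1/q$, while $\sqrt{\log\ell'}\ge q^{-1}\sqrt{\log\ell}$.
- The changes of $b$ over all rounds sum to less than $\epsilon/4$.

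So the lemma applies forever. The chain is infinite, and every chart $\Phi_n$ covers $|x|\le10$ in the original coordinate, with small defect.

A worldline that has $|x|<7$ in some $\Phi_n$ has $|x|<9$ in all later charts. Along it $R\to\infty$ as $t\to T$. At the starting times of the rounds we also have $\nu\to0$, because $h^\perp$ and the $y$-derivatives of $h$ tend to zero. By Lemma 2.1, it is a neck line with death time $T$.

A worldline with $|x|<1$ in $\Phi_0$ always has $|x|<3$. In every $\Phi_n$, the metric is at least $\frac12(T-t_0)\,dx^2$. So the ball of radius $\sqrt{T-t_0}$ about this worldline lies in the image of $\{|x|<7\}$. The worldline is therefore thick, and (II) holds. ∎

## 6. Proofs of Theorems A and B

**Proof of Theorem B.** Regard $(M,g(t))$ as part of a singular Ricci flow, and assume that alternative 1 fails. By [H], no blow-up limit is then a space form. By Lemma 2.2 and its proof, $\Sigma$ is compact and nonempty.

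We show that the set of thick neck points is open and closed in $M$. Note that if two neck points stay within distance $C\sqrt{T-t}$ of each other and one is thick, then so is the other.

- Let $p$ be thick. If $p$ satisfies (II), nearby points are thick. If $p$ satisfies (I), nearby points are neck points by thickness. They stay within $C\sqrt{T-t}$ of $p$, so they are thick.
- Let $p\in\Sigma$ be a limit of thick points. If $p$ satisfies (II), it is thick. If it satisfies (I), it stays within $C\sqrt{T-t}$ of a thick point, so again it is thick.

If there is a thick point, it follows that $\Sigma=M$. Lemma 2.2(a) then gives alternative 2.

Otherwise no point satisfies (II), and by §5 every point of $\Sigma$ has an active chart. Cover $\Sigma$ by finitely many of the neighborhoods $V$ from Proposition 4.3, belonging to points $p_1,\dots,p_m$. This gives the first assertion of alternative 3.

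Let $\Omega'$ be a component of $\Omega$. We claim that $\partial\Omega'\subset\Sigma$. If $x_i\in\Omega'$ tend to a boundary point, then a subsequence of $(x_i,T)$ goes out along a horn. The blow-up limit has two ends, so it is a cylinder, and $\nu(x_i,T)\to0$. Lemma 2.2(b) proves the claim.

Suppose $\Omega$ has $2m+1$ distinct components, and choose a point in each. Along a sequence $t\to T$, the rescalings at the $p_i$ converge to cylindrical solutions. Pass to a subsequence and group the $p_i$ whose rescaled distances stay bounded. We can then cover $\Sigma$ by at most $m$ disjoint compact domains, each with at most two boundary components, on which $R\ge c/(T-t)$.

The complement of these domains has at most $2m$ components. Each of them misses $\Sigma$, so by the claim it meets at most one component of $\Omega$. But for $t$ near $T$, the complement contains all $2m+1$ chosen points. This is a contradiction. Finally, each component of $\Omega$ has finitely many horns by (F2). ∎

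**Proof of Theorem A.** First, pinch times do not accumulate. Otherwise Lemma 2.2(b) gives neck lines with distinct death times converging to a neck line $\gamma$. In either case of Theorem 2.3, all but finitely many of them have the same death time as $\gamma$, a contradiction.

Each compact component of a time slice lies in a maximal smooth Ricci flow on a closed connected manifold inside $\mathcal M$. Call such a flow a *piece*. If $t$ is not a pinch time, then every component of $\mathcal M_t$ is compact, by (F1) and Lemma 2.2(c).

A piece begins at time $0$ or at a pinch time. Indeed, if it begins at $t_->0$, then $R$ is unbounded on it as $t\searrow t_-$, by (F1). Maximize $R$ on the piece over $[t_i,\bar t]$, where $\bar t$ is fixed and $t_i\searrow t_-$. This gives points with $R\to\infty$ and $\partial_tR\le0$. Their blow-up limit is not a shrinking space form, so $t_-$ is a pinch time.

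Let $0=T_0<T_1<\cdots$ consist of $0$ and the pinch times; if the list is finite, append $\infty$. We show by induction that only finitely many pieces meet the time interval $(T_i,T_{i+1})$. This is clear for $i=0$.

Suppose it holds for $i-1$. Applying Theorem B to the pieces that end at $T_i$ shows that $\mathcal M_{T_i}$ has finitely many components.

A piece that meets $(T_i,T_{i+1})$ exists at all times slightly larger than $T_i$. On it, $\min R$ is nondecreasing in time. By (F1), it therefore has a limit point in $\mathcal M_{T_i}$. Two distinct pieces cannot have limit points in the same component of $\mathcal M_{T_i}$: a neighborhood of a path joining those points would survive for a short time and connect the two pieces. This completes the induction.

Every singular time in $(T_i,T_{i+1})$ is the final time of one of these finitely many pieces. ∎

## 7. Proof of Theorem C

Let $\gamma$ have an active chart, and use the notation of Lemma 4.2. Put
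$$\varsigma_j=|\Theta_j|/r_j\asymp\sqrt{T-t_j}\;\ell_j^{-1-\mu}.$$
By (4.3), $\varsigma_j=|\Theta_j|^{1-1/k+o(1)}$. If $k\ge3$, then $\ell_j^{-2-\mu}\asymp|\Theta_j|/r_j^2$ decays geometrically, so the errors in (4.3) are summable. Thus
$$\varsigma_j^{-2}\asymp|\Theta_j|^{-2+2/k}\quad(k\ge3),\qquad\varsigma_j^{-2}=|\Theta_j|^{-1+o(1)}\quad(k=2).\tag{7.1}$$

The next lemma finds when, and at what scale, a nearby worldline stops being a neck.

**Lemma 7.1.** *Let $j$ be large, and let $\gamma'$ be any worldline through a position $z$ of $\Phi_j$ with $q/4\le|z|\le\frac12$. Then $\gamma'$ exists up to a time $t^*$ such that*
$$t^*-T=(z^k+o(1))\Theta_j,\qquad R(\gamma'(t^*))\asymp\varsigma_j^{-2},\qquad|\nu(\gamma'(t^*))|\ge c,$$
$$R(\gamma'(t))^{-1}\ge c\,(\varsigma_j^2+t^*-t)\quad\text{for }t\in[t_j,t^*].$$
*The constants do not depend on $j$ or $\gamma'$.*

*Proof.* Recenter at $\gamma'$ by (4.4), with $e=\ell_j^{-\mu}p_j(z)$. The new reference time is $T'=T+(z^k+o(1))\Theta_j$. As in Case 2 of Proposition 4.3, we obtain a good chart of radius $\ell\asymp\ell_j$. It has $\alpha_0=0$, index $1$, and $\mathfrak m\ge c$. For this chart and its zooms, put $\Theta=(T'-t)\ell^{-\mu}\alpha_1$ and $r=\ell\sqrt{T'-t}$. Initially $|\Theta|/r\asymp\varsigma_j$.

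The construction of the zoom and formula (4.2) do not require the center to be a neck line. Zoom repeatedly, as long as $\ell$ exceeds a large constant $\bar\ell$ independent of $j$. After each zoom, use (4.4) to reset $T'$ so that $\alpha_0=0$ again. By (4.2), this needs only $e=O(\ell^{-2\mu})$. Dividing the radius by $\sqrt{1+e}$, the chart stays good and (4.2) remains valid.

As in the first paragraph of the proof of Lemma 4.1, the index stays $1$, with $\mathfrak m\asymp1$ and $\Lambda\asymp1$. As in (4.3), each zoom multiplies both $\Theta$ and $r$ by $q(1+O(\ell^{-\mu}))$, apart from a bounded factor in the first zoom.

So $|\Theta|/r^2\asymp\ell^{-2-\mu}$ grows geometrically. The process stops at a time $t^*$ with $\ell\asymp\bar\ell$, and the errors have bounded sum. Hence $|\Theta|/r\asymp\varsigma_j$ throughout, which means that
$$T'-t\asymp\varsigma_j^2\,\ell^{2+2\mu}$$
at the start of each zoom. During a zoom, $R^{-1}$ is comparable to this quantity. Summing a geometric series gives both statements about $R$.

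The total change of $T'$, and the final value of $T'-t^*$, are $O(\varsigma_j^2\ell_j^2)=o(|\Theta_j|)$. This gives the formula for $t^*$.

At time $t^*$, (4.1) shows that $(T'-t^*)R$ varies by at least $c\bar\ell^{-\mu}$ within bounded rescaled distance of $\gamma'$. By (F2), $\nu(\gamma'(t^*))$ is bounded away from zero for large $j$. ∎

**Proof of Theorem C.** We always have $K(t)\ge c/(T-t)$, and $K(t)\asymp\max R(\cdot,t)$ near $T$ by Hamilton–Ivey pinching. In alternatives 1 and 2 of Theorem B the singularity is of Type I, and we take $k=2$.

Otherwise, let $p_1,\dots,p_m$ be the points from the proof of Theorem B, with orders $k_1,\dots,k_m$. Call $p_l$ *receding* if $z^{k_l}\Theta_j<0$ for some real $z$ and all large $j$. By (4.3), the sign of $\Theta_j$ is eventually constant. Let $k$ be the largest order of a receding point, or $k=2$ if there is none.

*Lower bound.* Suppose $k\ge3$. Apply Lemma 7.1 at a receding point of order $k$, with $z=\pm\frac12$ chosen so that $z^k\Theta_j<0$. By (7.1), we get times $t^*<T$ tending to $T$ with $K(t^*)\ge c(T-t^*)^{-2+2/k}$.

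*Upper bound.* Let $\omega=2-2/k$ if $k\ge3$, and let $\omega>1$ be arbitrary if $k=2$. Suppose that
$$(T-s_i)^\omega R(x_i,s_i)\to\infty.$$
The blow-up limit is not a space form. By (F3) and a diagonal argument, we may move the base points so that also $\nu(x_i,s_i)\to0$. By Lemma 2.2(b), we may assume $x_i\to p\in\Sigma$. The point $p$ lies in the neighborhood $V$ of some $p_l$, so it has $|z|<q/4$ in all the later charts $\Phi_j$ of $p_l$.

Since $(T-s_i)R(x_i,s_i)\to\infty$, the worldline of $x_i$ cannot have $|z|<q/4$ in all these charts with $t_j\le s_i$. By (4.5), there is a first $j=j(i)$ at which $q/4\le|z|\le\frac12$, and $t_j\le s_i$. Since $x_i\to p$, we have $j(i)\to\infty$.

Apply Lemma 7.1 to this worldline. By Lemma 2.1, $\nu\to0$ uniformly on it during $[t_j,s_i]$. So $s_i\le t^*$, and
$$c\,(\varsigma_j^2+t^*-s_i)\le R(x_i,s_i)^{-1}=o(T-s_i).$$
Therefore $T-t^*=(1+o(1))(T-s_i)>0$. It follows that $p_l$ is receding, so $k_l\le k$, and that $|\Theta_j|\asymp T-s_i$. By (7.1),
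$$R(x_i,s_i)\le C\varsigma_j^{-2}\le C(T-s_i)^{-\omega},$$
a contradiction. Hence $K(t)\le C(T-t)^{-\omega}$, and the theorem follows. ∎
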